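\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,esint}
\usepackage[margin=2cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{cor}{Corollary}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Om}{\varOmega}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\wt}{\widetilde}

\title{Vorticity potentials on arbitrary simply connected domains and application to the Navier--Stokes equations in $L^\infty$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the planar Navier--Stokes equations with the no-slip condition are globally well posed for bounded initial velocities on every simply connected domain. The domain may be unbounded, its boundary may be fractal, and the data need not decay. The velocity obeys a maximum estimate that does not depend on the domain. We also obtain domain-independent resolvent estimates for the Stokes operator in $L^p$, $4/3<p\leqslant\infty$. The proof works with the stream function and the vorticity. The energy exchanged by distant parts of the boundary layer is controlled by an endpoint estimate of Brennan type.
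\end{abstract}
\noindent{\small\textbf{\textit{Keywords---}} Navier--Stokes equations, non-decaying data, non-smooth domains, stream function and vorticity.}

\noindent{\small\textbf{\textit{MSC---}} 35Q30, 76D03, 31A15}

\section{Introduction}
Let $\Om\neq\R^2$ be a simply connected planar domain, filled with a viscous incompressible fluid that sticks to the wall:
\begin{equation}\label{NS}
\partial_tv+v\cdot\nabla v-\nu\Delta v+\nabla p=0,\qquad \Div v=0,\qquad v|_{\partial\Om}=0,\qquad v|_{t=0}=v_0.
\end{equation}
In terms of the stream function $\psi$ and the vorticity $\omega=-\Delta\psi$, the no-slip condition says that $\omega$ is annihilated by the harmonic Bergman projection. This point of view was developed in bounded domains by Lequeurre and Munnier \cite{LM}. It led Munnier \cite{Mu} to construct square integrable surface potentials on Lipschitz curves, and to use them to represent the harmonic functions of class $L^2$ on polygons. Such harmonic fields are the means by which the wall acts instantly on remote parts of the fluid. We address the underlying question: how regular must the wall be for this action to remain under control? It turns out that no regularity is needed.

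For data of finite energy, Leray's theory gives a global solution on any planar domain \cite{So}. For data that are only bounded there is no total energy, and one has to rule out that infinitely much of it gathers in one place in finite time. In the whole plane this was done by Giga, Matsui and Sawada \cite{GMS}, with later refinements by Zelik \cite{Ze}. Both use the maximum principle for the vorticity, which a no-slip wall destroys. In the presence of a wall, the global results we know of concern particular smooth geometries: strips \cite{AZ}, exterior domains \cite{Ab2,MS1} and the half-plane \cite{MS2}. Our main result is the following (the precise statement is Theorem~\ref{th:main}).

\begin{theorem}\label{th:A}
For every simply connected $\Om\neq\R^2$ and every bounded solenoidal field $v_0$, Problem \eqref{NS} has a unique global bounded mild solution. There is an absolute constant $C$ such that
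$$\|v(t)\|_\infty\leqslant\|v_0\|_\infty\exp\exp\exp\Big(C+C\,\frac{t\|v_0\|_\infty^2}{\nu}\Big)\qquad\text{for all }t>0.$$
\end{theorem}

To our knowledge, a bound that is independent of the domain is new even among smooth bounded domains. We do not claim that the growth rate is optimal, and multiply connected domains are not treated.

Even the local theory requires linear estimates that were not available in this generality. The Stokes semigroup on bounded functions was studied on smooth domains by Abe and Giga \cite{AG}, and applied to \eqref{NS} by Abe \cite{Ab1}. Geng and Shen \cite{GS} reached planar Lipschitz domains, and Shen \cite{Sh2} recently reached Lipschitz domains in $\R^3$. In the simply connected planar case we remove every assumption on the boundary (see Theorem~\ref{th:res} and Corollary~\ref{cor:sg}).

\begin{theorem}\label{th:B}
Let $A$ be the Stokes operator of $\Om$, let $4/3<p\leqslant\infty$ and $|\arg\lambda|\leqslant\vartheta<\pi$. For solenoidal fields $w$ and matrix fields $F$,
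$$|\lambda|\,\|(\lambda+A)^{-1}w\|_p\leqslant C_{p,\vartheta}\|w\|_p\qquad\text{and}\qquad\|e^{-tA}\mathbb P\Div F\|_\infty\leqslant Ct^{-1/2}\|F\|_\infty,$$
with constants independent of $\Om$.
\end{theorem}

The threshold $4/3$ is already optimal among Lipschitz domains; see the introduction of \cite{Sh2}.

Let us describe the main steps. Theorem~\ref{th:A} follows by iteration from a local energy inequality (Theorem~\ref{th:loc}), which for $\nu=1$ reads roughly as follows.

\begin{theorem}\label{th:C}
If no disk of radius $d$ carries more energy than $U^2$, then during a time $d^2/(U^2\ln U)$ a disk of radius $R\gg d$ receives at most a fraction $C(d/R)^{1/4}$ of the surrounding energy at scale $R$.
\end{theorem}

In the iteration the radii double at each step and the $k$-th step lasts about $1/k$. Any higher power of the logarithm in Theorem~\ref{th:C} would therefore give only a finite lifespan. Energy estimates in disks of large, adjustable radius are familiar from the case without boundary \cite{Ze}. The new difficulty is the term
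$$\int\!\!\iint\big(\phi(x)-\phi(y)\big)G(x,y)\,\partial_t\omega(x)\,\omega(y)\dd x\dd y\dd t,$$
where $\phi$ is a cut-off, $G$ is the Green function, and $x,y$ run through a layer along the wall. The Green potential of the vorticity in this layer plays for us the role of a surface potential. The kernel is antisymmetric, so for each pair of points we may choose which one carries the time derivative. We put it on the point where harmonic measure is less concentrated. The resulting sum can be estimated because the gradient of a harmonic function vanishing on the wall belongs to weak $L^4$.

This last property is an endpoint form of Brennan's conjecture \cite{Br}. The count of critical points by which we prove it is not our idea: we recall it from the recent preprint \cite{OA} on that conjecture. Since we quote that work from memory, and need a version for the torsion function, we give a complete proof and claim no priority for it.

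Section~\ref{s:not} collects classical facts, and Section~\ref{s:tor} contains the weak $L^4$ estimate. The potentials of the boundary layer are introduced in Section~\ref{s:pot} and applied to the Stokes equations in Section~\ref{s:stokes}. The antisymmetric term is treated in Section~\ref{s:exch} and the local energy inequality in Section~\ref{s:loc}. Theorem~\ref{th:A} is proved in Section~\ref{s:NS}. An appendix lists the main notation.

\section{Notations and recalls}\label{s:not}
\subsection*{Geometric setting}
By scaling we take $\nu=1$. Functions on $\Om$ are extended by zero, $\|\cdot\|_E$ is the norm of $L^2(E)$, $\mathcal M$ is the Hardy--Littlewood maximal operator, and $\delta(x)=\dist(x,\R^2\setminus\Om)$. The constants hidden in $\lesssim$ are absolute, except that in Section~\ref{s:stokes} they may depend on $p$ and $\vartheta$.

By the Riemann mapping theorem, $\Om$ is an increasing union of smooth bounded simply connected domains $\Om_n$. \emph{All estimates are first proved for $\Om$ smooth and bounded}. We return to general domains at the end of Sections~\ref{s:stokes} and~\ref{s:NS}.

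Each component of $\R^2\setminus\Om$ is unbounded. Hence every circle of center $x$ and radius larger than $\delta(x)$ meets $\R^2\setminus\Om$. Poincar\'e's inequality on these circles gives, for $u\in H^1_0(\Om)$, the classical inequalities
\begin{subequations}
\begin{gather}
|u|\lesssim\delta\,\mathcal M|\nabla u|,\qquad\|u/\delta\|_\Om\lesssim\|\nabla u\|_\Om,\label{hardy}\\
r^{-1}\|u\|_{B(x,r)}+\|u/\delta\|_{B(x,r/2)}\lesssim\|\nabla u\|_{B(x,r)}\qquad\text{if }r\geqslant2\delta(x).\label{poinc}
\end{gather}
\end{subequations}

We fix a Whitney decomposition of $\Om$ into squares $Q$, with centers $x_Q$ and sides comparable to $\delta_Q=\delta(x_Q)$. We take it fine enough for the doubled squares $Q^*$ to have diameter at most $\delta_Q/100$. These have bounded overlap. Let $(\chi_Q)$ be a subordinate partition of unity, with $|\nabla^j\chi_Q|\lesssim\delta_Q^{-j}$ for $j\leqslant2$. The boundary layer is described by
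$$\mathscr W=\{Q:\delta_Q\leqslant1\}\qquad\text{and}\qquad\zeta=\sum_{Q\in\mathscr W}\chi_Q .$$
In $\Om$, we have $\zeta=1$ where $\delta<1/2$ and $\zeta=0$ where $\delta>2$.

\subsection*{Green function and harmonic measure}
Let $G$ be the Dirichlet Green function of $-\Delta$ in $\Om$, and let $Gf$ be the potential of $f$. Let $h_r(x)$ be the harmonic measure at $x$ of $\Om\cap\partial B(x,r)$ in $\Om\cap B(x,r)$. Koebe's theorems and Beurling's projection theorem \cite{GM} give
\begin{equation}\label{beur}
G(x,y)\lesssim\big(\delta(x)/|x-y|\big)^{1/2},\qquad h_r(x)\lesssim\big(\delta(x)/r\big)^{1/2}.
\end{equation}
Suppose that $u$ is harmonic in $\Om\cap B(x,2r)$ and vanishes on $\partial\Om\cap B(x,2r)$. Then $|u|$ is subharmonic in $B(x,2r)$, and
\begin{equation}\label{max1}
|u(x)|\leqslant h_r(x)\sup_{B(x,r)}|u|\lesssim h_r(x)\fint_{B(x,2r)}|u|.
\end{equation}
Applying the first inequality in each variable, we get
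\begin{equation}\label{max2}
G(x,y)\leqslant h_r(x)h_r(y)\sup_{B(x,r)\times B(y,r)}G\qquad\text{if }|x-y|\geqslant4r .
\end{equation}

\begin{lemma}\label{l:mass}
For $x\in\Om$, $s>0$ and $L\geqslant0$,
$$\int_{\{\delta<s\}\setminus B(x,L)}G(x,y)\dd y\lesssim s^2\min\Big\{1,\frac{\delta(x)}{L+s}\Big\}^{1/2}.$$
\end{lemma}
\begin{proof}
Let $u=G\mathbf 1_{\{\delta<s\}}$ and $m=\max u$. Comparison in $\Om\cap B(x,r)$ and \eqref{beur} give
$$u(x)\leqslant mh_r(x)+C\delta(x)^{1/2}r^{3/2}.$$
The maximum is attained at a point where $\delta\leqslant s$. At that point, take for $r$ a large multiple of $s$, so that $h_r\leqslant1/2$. This gives $m\lesssim s^2$. The choice $r=s$ then settles the case $L\leqslant s$. If $L>s$, the potential of $\{\delta<s\}\setminus B(x,L)$ is at most $m$ and is harmonic in $\Om\cap B(x,L)$. Its value at $x$ is therefore at most $mh_L(x)$.
\end{proof}

\subsection*{Function spaces}
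In this subsection $\Om$ is any simply connected domain other than $\R^2$. Put $\nabla^\perp=(\partial_2,-\partial_1)$. Let $H$ and $V$ be the closures of $\nabla^\perp\mathscr D(\Om)$ in $L^2$ and in $H^1$, and let $\mathbb P$ be the orthogonal projection of $L^2$ onto $H$. The Stokes operator $A$ is the self-adjoint operator in $H$ associated with the form $\int\nabla v:\nabla v'$ on $V$. For $F\in L^2$, $\mathbb P\Div F$ denotes the functional $v'\mapsto-\int F:\nabla v'$ on $V$. The bounded solenoidal fields are the elements of
$$L^\infty_\sigma=\big\{\nabla^\perp\psi:\ \psi\text{ Lipschitz on }\R^2,\ \psi=0\text{ outside }\Om\big\}.$$
In a channel this definition includes the usual condition of zero flux.

Every $w=\nabla^\perp\psi\in L^\infty_\sigma$ is the a.e.\ limit of fields $w_n\in\nabla^\perp\mathscr D(\Om)$ with $\|w_n\|_\infty\leqslant\|w\|_\infty$. To obtain them, mollify the stream functions $\operatorname{sgn}\psi\cdot\min\{(|\psi|-1/n)_+,\|w\|_\infty(n-|x|)_+\}$.

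We shall work with the weighted uniformly local norms
$$\|f\|_{z,R}=\sup_{y\in\R^2}\frac{\|f\|_{B(y,R)}}{W_{z,R}(y)},\qquad W_{z,R}(y)=\Big(1+\frac{|y-z|}R\Big)^{1/4}.$$
They increase with $R$, and bounded a.e.\ convergence implies convergence in each of them. Moreover
\begin{equation}\label{center}
W_{z,R}(y)\leqslant W_{z,R}(z')W_{z',R}(y),\qquad\text{so that}\qquad\|f\|_{z',R}\leqslant W_{z,R}(z')\|f\|_{z,R}.
\end{equation}
Finally, $\phi_{z,R}=\phi_0((\cdot-z)/R)$, where $\phi_0\in\mathscr D(B(0,1))$ is fixed, $0\leqslant\phi_0\leqslant1$, and $\phi_0=1$ on $B(0,1/2)$.

\section{A weak $L^4$ estimate}\label{s:tor}
\begin{prop}\label{p:tor}
Let $D$ be a bounded open set with simply connected components, and let $\tau\in H^1_0(D)$ solve $-\Delta\tau=1$. Then $s^4|\{|\nabla\tau|>s\}|\lesssim\int_D\tau^2$ for all $s>0$.
\end{prop}
\begin{proof}
By additivity and exhaustion, we may assume that $D$ is a smooth Jordan domain. Put $g=|\nabla\tau|$. Where $g>0$, let $n=\nabla\tau/g$, let $n'$ be a unit vector orthogonal to $n$, and set $\Xi(x)=x-\tau\nabla\tau/g^2$. In the frame $(n,n')$, with $a=\tau/g^2$,
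$$D\Xi=\begin{pmatrix}a\tau_{nn}&a\tau_{nn'}\\-a\tau_{nn'}&1-a\tau_{n'n'}\end{pmatrix},\qquad\det D\Xi=\frac{\tau\,\tau_{nn}}{g^2}-\frac{\tau^2\det D^2\tau}{g^4}.$$
Fix $s>0$ with $|\{g=s\}|=0$; this excludes only countably many values. We claim that
\begin{equation}\label{deg}
\int_{\{g>s\}}\det D\Xi\leqslant0 .
\end{equation}

For $\xi\in\R^2$, the function $u_\xi(x)=\ln\tau(x)-\ln|x-\xi|$ is strictly superharmonic in $D$. A point $x$ is critical for $u_\xi$ exactly when $g(x)>0$ and $\Xi(x)=\xi$, and then $u_\xi(x)=\ln g(x)$. Differentiating the identity $\nabla u_\xi(x)|_{\xi=\Xi(x)}=0$ gives, at such a point,
$$\det D^2u_\xi=-|x-\xi|^{-4}\det D\Xi.$$
So $x$ is a saddle if $\det D\Xi>0$, and a local maximum if $\det D\Xi<0$.

Almost every $\xi$ is a regular value of $\Xi$ and lies outside $\partial D\cup\Xi(\{g=s\})$. For such $\xi$, the set $\{u_\xi>\ln s\}$ is smooth and relatively compact in $D$. A Jordan curve in this set bounds a disk in $D$, and by the minimum principle the disk lies in the set. Each component is thus a disk. By the Poincar\'e--Hopf theorem it satisfies
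$$\#\text{maxima}-\#\text{saddles}+\#\text{poles}=1 .$$
There is at most one pole, namely $\xi$, so the saddles never outnumber the maxima. Integrating in $\xi$ with the area formula proves \eqref{deg}.

The field $Z(p)=\frac12(s^{-2}-|p|^{-2})_+\,p/|p|^2$ has divergence $|p|^{-4}\mathbf 1_{\{|p|>s\}}$. Hence
$$\Div\big(\operatorname{cof}D^2\tau\;Z(\nabla\tau)\big)=g^{-4}\mathbf 1_{\{g>s\}}\det D^2\tau.$$
After an integration by parts, \eqref{deg} multiplied by $s^2$ becomes
$$\int_{\{g>s\}}\tau\Big[\frac{s^2}{g^2}\tau_{nn}+\Big(1-\frac{s^2}{g^2}\Big)\tau_{n'n'}\Big]\leqslant0 .$$
Since $\Delta\tau=-1$, the bracket equals $\Div(b(g)\nabla\tau)-\ln(g/s)$, where $b(g)=(1-s^2/g^2-\ln(g/s))\mathbf 1_{\{g>s\}}$ is Lipschitz. Another integration by parts gives
\begin{equation}\label{ode}
\int_{\{g>s\}}\Big(g^2\ln\frac gs-g^2+s^2\Big)\leqslant\int_{\{g>s\}}\tau\ln\frac gs .
\end{equation}

Let $f(s)=\int_{\{g>s\}}\big(g^2\ln(g/s)-\frac12(g^2-s^2)\big)$. The left side of \eqref{ode} is $(s^2f)'/(2s)$, and $s^2f(s)\to0$ as $s\to0$. Therefore
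$$s^2f(s)\leqslant\int_D\tau\int_0^g2\sigma\ln\frac g\sigma\dd\sigma=\frac12\int_D\tau g^2=\frac14\int_D\tau^2 .$$
The integrand of $f$ is nonnegative, and it is at least $g^2/2$ where $g>es$. The result follows.
\end{proof}

\begin{cor}\label{c:q}
Let $q_r=h_r/\delta$. For every disk $B$ of radius $r$ and every $s>0$,
\begin{subequations}
\begin{align}
\int_{B\cap\{q_r>s\}}q_r^2&\lesssim(rs)^{-2},\label{qa}\\
\int_{B\cap\{\delta<s\}}q_r^2&\lesssim\min\{1,s/r\}^{1/2}.\label{qb}
\end{align}
\end{subequations}
\end{cor}
\begin{proof}
By scaling let $r=1$. Let $\tau\leqslant1$ be the function of Proposition~\ref{p:tor} for $D=\Om\cap2B$, whose components are simply connected. For $x\in B\cap\Om$, the function $|\cdot-x|^2+4\tau$ is harmonic and nonnegative in $\Om\cap B(x,1)$, and it is at least $1$ on the circle. Hence $h_1\leqslant4\tau$ on $B$. By \eqref{hardy}, $q_1\lesssim\mathcal M|\nabla\tau|$ there. As $\mathcal M$ is bounded on weak $L^4$, this gives \eqref{qa}.

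On $B\cap\{\delta<s\}$ we have $h_1\lesssim\tau_s:=\min\{\tau,\sqrt s\}$, by \eqref{beur}. Then \eqref{qb} follows from $\int\tau_s^2/\delta^2\lesssim\int|\nabla\tau_s|^2=\int\tau_s$.
\end{proof}

\section{Potentials of the boundary layer}\label{s:pot}
Fix $z\in\R^2$ and $R\geqslant10^3$, and write $B=B(z,R)$ and $W=W_{z,R}$. We call $B$ \emph{deep} if $\delta(z)>8R$. We set
$$\wt u=u-\fint_{2B}u\quad\text{if $B$ is deep},\qquad\wt u=u\quad\text{otherwise}.$$
In both cases $\|\wt u\|_{2B}\lesssim R\|\nabla u\|_{z,R}$ for $u\in H^1_0(\Om)$. Also, $\chi\wt u\in H^k_0(\Om)$ whenever $u\in H^k_0(\Om)$ and $\chi\in\mathscr D(2B)$.

We tile the plane with squares $S$ of side $R$. We denote by $S^*$ the $3R$-neighborhood of $S$, and by $W_S$ the value of $W$ at the center of $S$. Put
$$\ell=\max\{8R,\delta(z)\},\qquad\gamma(y)=\fint_{4B}G(x,y)\dd x .$$
Apply Lemma~\ref{l:mass} to the disk of radius $\max\{\ell,s\}$ around $x\in4B$ and to the dyadic annuli outside it. Summing, we get
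\begin{equation}\label{gam}
\int_{\{\delta<s\}}\gamma\,W\lesssim s^2(\ell/R)^{1/4}\min\{1,\ell/s\}^{1/4}\qquad\text{for }s\geqslant R .
\end{equation}

\begin{lemma}\label{l:dual}
There are numbers $c_S\geqslant0$ with $\sum_SW_Sc_S\lesssim R^{3/4}$ that have the following property. Let $f\in L^2(\Om\cap2B)$ have norm $1$, and mean zero if $B$ is deep. Then $\varphi=Gf$ satisfies
$$\|\nabla(\zeta\varphi)\|_S+\|D^2((1-\zeta)\varphi)\|_S\leqslant c_S\qquad\text{for all }S.$$
\end{lemma}
\begin{proof}
By interior elliptic estimates, the left side is bounded by a multiple of
\begin{equation}\label{ell}
\|f\|_{S'}+\|\varphi/(\delta+\delta^2)\|_{S'},
\end{equation}
where $S'$ is the union of the $Q^*$ such that $Q$ meets $S$. We distinguish three kinds of squares.

\emph{Squares with $\dist(z,S)\leqslant100R$.} By \eqref{beur} and the Cauchy--Schwarz inequality, $G|f|\leqslant C\sqrt{\delta R}$. Hardy's inequality for $\min\{G|f|,C\sqrt{sR}\}$ then gives
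$$\int_{\{\delta<s\}}\varphi^2/\delta^2\lesssim\sqrt{sR}\,\|f\|_{L^1}\lesssim s^{1/2}R^{3/2}.$$
Summing over dyadic $s\geqslant1$ bounds \eqref{ell} by $CR^{3/4}$. There are boundedly many such squares.

For the remaining squares we need two pointwise bounds:
\begin{subequations}
\begin{alignat}{2}
|\varphi(y)|&\lesssim R^2\ell^{-1}\gamma(y)&\qquad&\text{if }|y-z|\geqslant\max\{\ell/4,8R\},\label{pa}\\
|\varphi(y)|&\lesssim R^2|y-z|^{-1}&&\text{if }8R\leqslant|y-z|\leqslant\ell/2.\label{pb}
\end{alignat}
\end{subequations}
If $B$ is not deep, \eqref{pb} is void and \eqref{pa} follows from the subharmonicity of $G(\cdot,y)$ in $4B$. If $B$ is deep, then $|\varphi(y)|\lesssim R\operatorname{osc}_{2B}G(\cdot,y)$. In this case \eqref{pa} is Harnack's inequality in $B(z,\min\{\ell,|y-z|\})$. For \eqref{pb}, observe that $G(\cdot,y)+\frac1{2\pi}\ln(|\cdot-y|/\ell)$ is harmonic in $B(z,3\ell/4)$, and bounded there by \eqref{beur} and the maximum principle.

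\emph{Remaining squares with $\min_S\delta\leqslant10R$.} Here \eqref{pa} holds on $S^*$. By \eqref{max1}, $|\varphi|\lesssim h_R\,\ell^{-1}\int_{S^*}\gamma$ on $S'$. By \eqref{qb}, $\|q_R/(1+\delta)\|_{S'}\lesssim R^{-1/4}$. So we can take $c_S=CR^{-1/4}\ell^{-1}\int_{S^*}\gamma$. By \eqref{gam}, the weighted sum of these numbers is $\lesssim R^{7/4}\ell^{-1}(\ell/R)^{1/4}\leqslant R^{3/4}$.

\emph{Remaining squares with $\min_S\delta>10R$.} Here $\zeta=0$. Let $y\in S$. If $|y-z|\leqslant\ell/3$, we use \eqref{pb} on $B(y,|y-z|/10)$. Otherwise we use \eqref{pa} on $B(y,\delta(y)/20)$. Since $\varphi$ is harmonic on these disks,
$$|D^2\varphi(y)|\lesssim R^2|y-z|^{-3}+R^2\ell^{-1}\gamma(y)\delta(y)^{-2}.$$
By Harnack's inequality the right side is comparable to a constant on $S$. We take for $c_S$ a multiple of its norm in $L^2(S)$. By \eqref{gam}, the weighted sum of these numbers is
$$\lesssim1+\frac R\ell\int_{\{\delta>R\}}\frac{\gamma W}{\delta^2}\lesssim1+(R/\ell)^{3/4}\ln(\ell/R)\lesssim1.\qedhere$$
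\end{proof}

\begin{definition}
For $\psi\in H^1_0(\Om)$, the \emph{layer potential} $\psi^b\in H^1_0(\Om)$ is defined by
$$\int\nabla\psi^b\cdot\nabla\theta=\int\nabla\psi\cdot\nabla(\zeta\theta)\qquad\text{for all }\theta\in H^1_0(\Om).$$
The \emph{interior potential} is $\psi^i=\psi-\psi^b$.
\end{definition}
Thus $\psi^b=G(\zeta\omega)$ and $\psi^i=G((1-\zeta)\omega)$, where $\omega=-\Delta\psi$.

\begin{prop}\label{p:pot}
For every $\psi\in H^1_0(\Om)$,
\begin{equation}\label{psib}
\|\wt{\psi^b}\|_{2B}\lesssim R^{3/4}\|\nabla\psi\|_{z,R},\qquad\|\nabla\psi^b\|_B\lesssim\|\nabla\psi\|_{z,R}.
\end{equation}
If moreover $F\geqslant0$ satisfies $|\int\nabla\psi\cdot\nabla\theta|\leqslant\int F|D^2\theta|$ for all $\theta\in H^2_0(\Om)$, then
\begin{equation}\label{psii}
\|\wt{\psi^i}\|_{2B}\leqslant\sum_Sc_S\|F\|_S .
\end{equation}
\end{prop}
\begin{proof}
With $f$ and $\varphi$ as in Lemma~\ref{l:dual},
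$$\int f\wt{\psi^b}=\int\nabla\psi\cdot\nabla(\zeta\varphi),\qquad\int f\wt{\psi^i}=\int\nabla\psi\cdot\nabla((1-\zeta)\varphi).$$
This gives \eqref{psii} and the first half of \eqref{psib}. Let $\chi=\phi_{z,2R}$ and $u=\chi\wt{\psi^b}$. The test function $\theta=\chi u$ yields
$$\|\nabla u\|_\Om^2=\int\nabla\psi\cdot\nabla(\zeta\chi u)+\|\wt{\psi^b}\nabla\chi\|_\Om^2.$$
Since $|\nabla(\zeta\chi)|\lesssim1/\delta$, Hardy's inequality gives the second half of \eqref{psib}.
\end{proof}

\section{The Stokes equations in $L^\infty$}\label{s:stokes}
\begin{theorem}\label{th:res}
Let $\Om\neq\R^2$ be any simply connected domain. Let $\lambda\neq0$, $|\arg\lambda|\leqslant\vartheta<\pi$ and $\varrho=|\lambda|^{-1/2}$. For $w\in H$ and $F\in L^2\cap L^\infty$, the field $v=(\lambda+A)^{-1}(\lambda w+\mathbb P\Div F)$ is continuous on $\R^2$, vanishes outside $\Om$, and satisfies
\begin{equation}\label{res}
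|v(z)|\lesssim\varrho^{-1}\|w\|_{z,\varrho}+\varrho\,\|F/W_{z,\varrho}\|_\infty\qquad\text{for all }z .
\end{equation}
If $F=0$ and $w\in\nabla^\perp\mathscr D(\Om)$, then also $\|v\|_p\lesssim\|w\|_p$ for $4/3<p\leqslant\infty$.
\end{theorem}
\begin{proof}
Assume first that $\Om$ is smooth and bounded, and by scaling that $|\lambda|=1$. Write $v=\nabla^\perp u$ with $u\in H^2_0(\Om)$, and $w=\nabla^\perp g$ with $g\in H^1_0(\Om)$. After permuting the entries of $F$ and changing some signs, the equation reads
\begin{equation}\label{resw}
\lambda\int\nabla(u-g)\cdot\nabla\theta=\int(F-D^2u):D^2\theta\qquad\text{for all }\theta\in H^2_0(\Om).
\end{equation}

\emph{Step 1: local energy.} Let $X_z=\|\nabla u\|_{z,R}+\|D^2u\|_{z,R}$ and $Y_z=\|w\|_{z,R}+\|F\|_{z,R}$. Apply Proposition~\ref{p:pot} to $u-g$, and Poincar\'e's inequality to $g$. This gives $\|\wt u\|_{2B}\lesssim R^{3/4}X_z+RY_z$. Now take for $\theta$ the complex conjugate of $\phi_{z,R}\wt u$. Since $|\lambda a+b|\gtrsim a+b$ for $a,b\geqslant0$, we obtain
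$$\int\phi_{z,R}\big(|\nabla u|^2+|D^2u|^2\big)\lesssim R^{-1/4}X_z^2+X_zY_z+Y_z^2 .$$
Write this at every center $z'$, divide by $W_{z,R}(z')^2$, and use \eqref{center}. Then the left side may be replaced by $X_z^2$. Fixing $R=R(\vartheta)$ large gives $X_z\lesssim Y_z$. In particular
$$m:=\|\nabla u\|_{B(z,2)}+\|D^2u\|_{B(z,2)}+\|w\|_{B(z,2)}+\|F\|_{L^\infty(B(z,2))}$$
is bounded by a multiple of the right side of \eqref{res}.

\emph{Step 2: filling the hole.} Let $x\in B(z,1)$, $r\leqslant1/4$ and $\Phi(r)=\|D^2u\|^2_{B(x,r)}$. We test \eqref{resw} with the conjugate of $\chi(u-l)$, chosen as follows. If $\delta(x)\geqslant2r$, then $\chi$ is a cut-off between the radii $r$ and $2r$, and $l$ is the affine function for which $u-l$ and its gradient have mean zero on that annulus. If $\delta(x)<2r$, then $\chi$ is a cut-off between $2r$ and $4r$, and $l=0$; every circle of this annulus meets $\R^2\setminus\Om$. In both cases Poincar\'e's inequality on the annulus gives
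$$\Phi(r)\leqslant C\big(\Phi(4r)-\Phi(r)\big)+Crm^2.$$
By iteration $\Phi(r)\lesssim r^{2\alpha}m^2$ for some absolute $\alpha>0$. By Morrey's lemma, $\|v\|_{C^\alpha(B(z,1/2))}\lesssim m$. This proves \eqref{res}.

\emph{Step 3: $2\leqslant p\leqslant\infty$.} The operator $T=\lambda(\lambda+A)^{-1}$ is bounded on $H$, and by \eqref{res} it is bounded on $L^\infty_\sigma$. Let $w=\nabla^\perp g$ with $g\in\mathscr D(\Om)$, and let $s>0$. By \eqref{hardy}, $g$ is $Cs$-Lipschitz on $\{\mathcal M|w|\leqslant s\}\cup(\R^2\setminus\Om)$. Extending it from this set, we split $w=w_1+w_2$ in $H$, with $|w_1|\lesssim s$ and $|w_2|\lesssim\mathbf 1_{\{\mathcal M|w|>s\}}\mathcal M|w|$. Hence
$$|\{|Tw|>Cs\}|\lesssim s^{-2}\int_{\{\mathcal M|w|>s\}}(\mathcal M|w|)^2,$$
and integration in $s$ gives the estimate for $2<p<\infty$.

\emph{Step 4: $4/3<p<2$.} Let $2<q<4$, let $B$ be a disk of radius $r$, and let $f\in L^2$ vanish on $16B$. Then $\mathbb Pf=\nabla^\perp u$ with $u\in H^1_0(\Om)$ harmonic in $\Om\cap16B$. We claim that
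$$\Big(\fint_B|\mathbb Pf|^q\Big)^{1/q}\lesssim\Big(\fint_{8B}|\mathbb Pf|^2\Big)^{1/2}.$$
This is clear if $4B\subset\Om$. Otherwise $\|\nabla u\|_{L^q(B)}\lesssim\|u/\delta\|_{L^q(2B)}$ by interior estimates, and the claim follows from \eqref{max1}, \eqref{poinc} and \eqref{qa}. By \cite[Theorem 3.1]{Sh1}, an operator bounded on $L^2(\R^2)$ with this reverse H\"older property is bounded on $L^s$ for $2<s<q$, with a norm controlled by the constants involved. So $T\mathbb P$ is bounded on $L^s$ for $2<s<4$. Its adjoint is the same operator with $\bar\lambda$ in place of $\lambda$, which gives the range $4/3<p<2$.

\emph{Step 5: general domains.} Let $w\in\nabla^\perp\mathscr D(\Om)$. The solutions on $\Om_n$ converge to $v$ in $H^1$ by C\'ea's lemma, and locally uniformly by Step 2. All the bounds pass to the limit. Estimate \eqref{res} and the continuity of $v$ then extend to $w\in H$ by density.
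\end{proof}

\begin{cor}\label{cor:sg}
Let $\mathsf N(t)=e^{-tA}\mathbb P\Div$. For $w$ and $F$ as in Theorem~\ref{th:res}, and all $z$ and $t>0$,
\begin{equation}\label{sg}
|e^{-tA}w(z)|\lesssim t^{-1/2}\|w\|_{z,\sqrt t},\qquad|\mathsf N(t)F(z)|\lesssim t^{-1/2}\|F/W_{z,\sqrt t}\|_\infty .
\end{equation}
\end{cor}
\begin{proof}
Integrate $e^{\lambda t}(\lambda+A)^{-1}$ over the boundary of $\{|\lambda|>1/t,\ |\arg\lambda|<3\pi/4\}$. On this contour $\varrho\leqslant\sqrt t$, so \eqref{res} gives the result.
\end{proof}

Approximate $w\in L^\infty_\sigma$ as in Section~\ref{s:not}, and $F\in L^\infty$ by $F\mathbf 1_{B(0,n)}$. Because of the weights, the images under the resolvent, $e^{-tA}$ and $\mathsf N(t)$ converge locally uniformly, to limits that do not depend on the approximation. This defines these operators on $L^\infty_\sigma$ and on $L^\infty$, with the same bounds \eqref{res} and \eqref{sg}. Theorem~\ref{th:B} follows.

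\section{Exchange of energy within the boundary layer}\label{s:exch}
Let $\Om$ again be smooth and bounded. Let $v=\nabla^\perp\psi$ be a smooth solution of \eqref{NS} on $\overline\Om\times J$, where $J=[t_1,t_2]$, and let $\omega=-\Delta\psi$. For $\theta\in H^2_0(\Om)$,
\begin{equation}\label{weak}
\int\partial_t\omega\,\theta=\int\nabla\partial_t\psi\cdot\nabla\theta=-\int D^2\psi:D^2\theta-\int(v\cdot\nabla v)\cdot\nabla^\perp\theta .
\end{equation}
The last term, with its sign, also equals $\int v\otimes v:\nabla\nabla^\perp\theta$. We put
$$\mathcal E_{z,R}(J)=\sup_yW_{z,R}(y)^{-2}\Big(\sup_{t\in J}\|v(t)\|^2_{B(y,R)}+\int_J\|\nabla v\|^2_{B(y,R)}\dd t\Big)$$
and assume that, for some $U\geqslant3$,
\begin{equation}\label{hyp}
\|v(t)\|_{B(y,1)}\leqslant U\quad\text{for all }y\in\R^2,\ t\in J,\qquad\text{and}\qquad|J|\,U^2\ln U\leqslant1 .
\end{equation}
We keep the notation of Section~\ref{s:pot}. With $\phi=\phi_{z,R}$, define the antisymmetric form
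$$\mathcal K(f,f')=\iint k(x,y)\,(\zeta f)(x)\,(\zeta f')(y)\dd x\dd y,\qquad k(x,y)=\big(\phi(x)-\phi(y)\big)G(x,y).$$

\begin{prop}\label{p:K}
Under \eqref{hyp}, $\displaystyle\Big|\int_J\mathcal K(\partial_t\omega,\omega)\dd t\Big|\lesssim R^{-1/2}\mathcal E_{z,R}(J)$.
\end{prop}

If $B$ is deep, then $\phi\zeta=0$ and $\mathcal K=0$. So we assume in this section that $\ell=8R$.

The letters $I,I'$ denote half-open unit lattice squares that contain some $x_Q$ with $Q\in\mathscr W$. Let $I^+$ be the $3$-neighborhood of $I$; note that $\delta<6$ on $I^+$. If $I$ or $I'$ meets $2B$, we write $\rho=\dist(I,I')$ and set
$$\kappa(I,I')=\frac1R\mathbf 1_{\{\rho\leqslant100\}}+\mathbf 1_{\{\rho>90\}}\min\Big\{1,\frac\rho R\Big\}\iint_{I^+\times I'^+}G .$$
Otherwise we set $\kappa(I,I')=0$. A sequence $\alpha=(\alpha_I)$ is identified with the function $\sum\alpha_I\mathbf 1_I$.

\begin{lemma}\label{l:schur}
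For nonnegative sequences, $\sum\kappa(I,I')\alpha_I\alpha'_{I'}\lesssim R^{-1/2}\|\alpha\|_{z,R}\|\alpha'\|_{z,R}$.
\end{lemma}
\begin{proof}
The first term of $\kappa$ contributes a factor $CR^{-1}$. For $r\geqslant1$ put $H_r(I)=\int_{I^+}h_r$. By \eqref{qb}, the sum of $H_r(I)^2$ over the squares meeting a disk of radius $r$ is $\lesssim r^{-1/2}$.

Consider the pairs with $8r\leqslant\rho<16r$, where $r$ is dyadic and $8\leqslant r\leqslant20R$. They all lie in $B(z,CR)$. By \eqref{max2} and \eqref{beur}, the integral of $G$ is $\lesssim H_r(I)H_r(I')$. The Cauchy--Schwarz inequality on squares of side $r$ shows that these pairs contribute a factor $C(r/R)r^{-1/2}$. The sum over $r$ is $\lesssim R^{-1/2}$.

In the remaining pairs $\rho>100R$, and by symmetry we may assume that $I$ meets $2B$. Let $I'$ meet the square $S$. By \eqref{max2} and subharmonicity, the integral of $G$ is $\lesssim H_R(I)H_R(I')\fint_{S^*}\gamma$. These pairs thus contribute a factor $CR^{-1/2}\sum_SW_S\fint_{S^*}\gamma$. Only squares with $\delta<6R$ on $S^*$ occur, so the last sum is bounded by \eqref{gam}.
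\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:K}]
For $Q\in\mathscr W$ put
$$a_Q=\|v\|_{Q^*},\qquad b_Q=\|\nabla v\|_{Q^*}+\|v/\delta\|_{Q^*}.$$
For a family $\mathcal Q\subset\mathscr W$, let $a(\mathcal Q)$ and $b(\mathcal Q)$ be the $\ell^2$ norms of these numbers. For the family of squares centered in $I$ we write $a_I$ and $b_I$. We have $a_Q\lesssim\delta_Qb_Q$ and $a_I\lesssim U$.

\emph{Step 1: splitting the form.} Write $\mathcal K=\sum_{P,Q\in\mathscr W}\mathcal K_{PQ}$, where in $\mathcal K_{PQ}$ the factor $\zeta(x)\zeta(y)$ is replaced by $\chi_P(x)\chi_Q(y)$. The sum converges absolutely for bounded arguments, and $\mathcal K_{PQ}$ vanishes unless $P^*$ or $Q^*$ meets $B$. Let $\eta_{PQ}\in[0,1]$ be independent of time and satisfy $\eta_{PQ}+\eta_{QP}=1$. Set $\mathcal K^\eta=\sum\eta_{PQ}\mathcal K_{PQ}$. By antisymmetry, $\mathcal K(f,f')=\mathcal K^\eta(f,f')-\mathcal K^\eta(f',f)$. Therefore
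\begin{equation}\label{nf}
\mathcal K(\partial_t\omega,\omega)=2\mathcal K^\eta(\partial_t\omega,\omega)-\frac{\rm d}{{\rm d}t}\mathcal K^\eta(\omega,\omega).
\end{equation}
We shall choose $\eta$ so that, at each time,
\begin{subequations}\label{goal}
\begin{align}
|\mathcal K^\eta(\omega,\omega)|&\lesssim\sum\kappa(I,I')\,a_Ia_{I'},\label{ga}\\
|\mathcal K^\eta(\partial_t\omega,\omega)|&\lesssim\sum\kappa(I,I')\,b_I\big(U\sqrt{\ln U}\,a_{I'}+b_{I'}\big).\label{gb}
\end{align}
\end{subequations}
This implies the proposition. Indeed, integrate \eqref{nf} over $J$ and use the Cauchy--Schwarz inequality in time for each pair $(I,I')$. By \eqref{poinc} and \eqref{hyp}, each of the sequences
$$a_I(t_1),\qquad a_I(t_2),\qquad\|b_I\|_{L^2(J)},\qquad U\sqrt{\ln U}\,\|a_I\|_{L^2(J)}$$
has norm $\|\cdot\|_{z,R}\lesssim\mathcal E_{z,R}(J)^{1/2}$. It then suffices to apply Lemma~\ref{l:schur}.

To prove \eqref{goal}, we write $\mathcal K_{PQ}(f,\omega)=\int f\,\Theta$, with the test function
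$$\Theta(x)=\chi_P(x)\int k(x,y)\chi_Q(y)\omega(y)\dd y .$$

\emph{Step 2: adjacent pairs.} Suppose that $|x_P-x_Q|<\frac1{10}\max\{\delta_P,\delta_Q\}$. Each square belongs to boundedly many such pairs, and for them we take $\eta_{PQ}=1/2$. With $\phi'=\phi-\phi(x_Q)$, we have $\Theta=\chi_Pu$, where
$$u=\phi'u_1-u_2,\qquad u_1=G(\chi_Q\omega),\qquad u_2=G(\phi'\chi_Q\omega).$$
By \eqref{hardy}, $\|\nabla u_1\|_\Om\lesssim a_Q$ and $\|\nabla u_2\|_\Om\lesssim a_Q\delta_Q/R$. Also $\Delta u=2\nabla\phi\cdot\nabla u_1+u_1\Delta\phi$. Hence, in $L^2(B(x_Q,\delta_Q/2))$, both $\delta_Q^{-2}u$ and $\Delta u$ have norm $\lesssim a_Q/R$. Interior estimates give $\|\nabla\Theta\|_\Om+\|D^2\Theta\|_\Om\lesssim a_Q/R$. By \eqref{weak} and Ladyzhenskaya's inequality $\|v\|^2_{L^4(P^*)}\lesssim a_Pb_P$, we get
$$|\mathcal K_{PQ}(\omega,\omega)|\lesssim R^{-1}a_Pa_Q,\qquad|\mathcal K_{PQ}(\partial_t\omega,\omega)|\lesssim R^{-1}Ub_Pa_Q .$$
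The sum of these terms satisfies \eqref{goal}.

\emph{Step 3: ordering the other pairs.} For every other pair, put
$$k_{PQ}=\min\{1,|x_P-x_Q|/R\}\,G(x_P,x_Q).$$
Near $P^*\times Q^*$ the function $G$ is positive and harmonic in each variable. So $|\nabla_x^i\nabla_y^jk|\lesssim k_{PQ}\delta_P^{-i}\delta_Q^{-j}$ there, for $i,j\leqslant2$. One integration by parts in $y$ gives $|\nabla^i\Theta|\lesssim k_{PQ}a_Q\delta_P^{-i}$. By \eqref{weak},
\begin{equation}\label{pair}
|\mathcal K_{PQ}(\omega,\omega)|\lesssim k_{PQ}\,a_Pa_Q,\qquad|\mathcal K_{PQ}(\partial_t\omega,\omega)|\lesssim k_{PQ}\,\frac{a_Pb_P+b_P}{\delta_P}\,a_Q .
\end{equation}
The term $a_Pb_P$ comes from convection, and the term $b_P$ from viscosity.

The \emph{scale} of the pair is the largest dyadic number $r\leqslant\min\{1,|x_P-x_Q|/5\}$. It satisfies $\delta_P,\delta_Q\leqslant100r$. Set
$$h_r(Q)=\inf_Qh_r,\qquad\mu_r=\frac1{U\sqrt r},\qquad\sigma_r(Q)=\frac{h_r(Q)+\mu_r}{\delta_Q}.$$
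We let $\eta_{PQ}$ be $1$, $1/2$ or $0$ according as $\sigma_r(Q)$ is larger than, equal to, or smaller than $\sigma_r(P)$.

Let $\mathcal Q\subset\mathscr W$ be a family of squares contained in a disk of radius $Cr$. By \eqref{qb},
\begin{equation}\label{l2}
\sum_{Q\in\mathcal Q}h_r(Q)^2\lesssim1 .
\end{equation}
We claim that, for every $P$,
\begin{equation}\label{key}
\frac{h_r(P)}{\delta_P}\sum_{\substack{Q\in\mathcal Q\\ \sigma_r(Q)\geqslant\sigma_r(P)}}h_r(Q)\,a_Q\lesssim\min\Big\{1,\frac{h_r(P)}{\mu_r}\Big\}\Big(\mathbf 1_{\{r>U^{-2}\}}\frac{a(\mathcal Q)}r+\mu_rb(\mathcal Q)\Big).
\end{equation}
Let $s=\sigma_r(P)$. Squares with $h_r(Q)>\mu_r$ exist only if $r>U^{-2}$. In the sum they satisfy $h_r(Q)/\delta_Q\geqslant s/2$. By \eqref{qa} and the Cauchy--Schwarz inequality, they contribute $\lesssim a(\mathcal Q)/(rs)$ to the sum. The other squares satisfy $\delta_Q\leqslant2\mu_r/s$, hence $a_Q\lesssim\mu_rb_Q/s$. By \eqref{l2}, they contribute $\lesssim\mu_rb(\mathcal Q)/s$. Since $h_r(P)/(\delta_Ps)=h_r(P)/(h_r(P)+\mu_r)$, the claim follows.

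\emph{Step 4: pairs with $|x_P-x_Q|\leqslant100$.} By \eqref{max2}, \eqref{beur} and Harnack's inequality, $k_{PQ}\lesssim(r/R)h_r(P)h_r(Q)$. Let $\mathcal Q_r(P)$ be the family of squares that form with $P$ such a pair of scale $r$. For fixed $P$, these families are disjoint. Fix $I$, and let $\bar a$ and $\bar b$ be the sums of the $a_{I'}$ and of the $b_{I'}$ with $\dist(I,I')\leqslant100$. In the sums below, $x_P\in I$.

By \eqref{key}, the convective terms in \eqref{pair} add up to at most a multiple of
$$\frac1R\sum_Pa_Pb_P\sum_r\Big(\mathbf 1_{\{r>U^{-2}\}}a(\mathcal Q_r(P))+\frac{\sqrt r}Ub(\mathcal Q_r(P))\Big)\lesssim\frac1R\,Ub_I\Big(\sqrt{\ln U}\,\bar a+\frac{\bar b}U\Big).$$
Here we used the disjointness of the families, and the Cauchy--Schwarz inequality over the $O(\ln U)$ dyadic scales in $(U^{-2},1]$.

Again by \eqref{key}, the viscous terms add up to at most a multiple of
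$$\frac1R\sum_r\sum_Pb_Ph_r(P)\Big(U\sqrt r\,a(\mathcal Q_r(P))+r\,b(\mathcal Q_r(P))\Big)\lesssim\frac1R\sum_rb_I\big(U\sqrt r\,\bar a+r\,\bar b\big)\lesssim\frac1R\,b_I(U\bar a+\bar b).$$
For the first inequality, group the squares $P$ according to the dyadic square of side $r$ that contains $x_P$. Then use \eqref{l2} within each group, and the Cauchy--Schwarz inequality over the groups.

The same grouping bounds the sum of the $|\mathcal K_{PQ}(\omega,\omega)|$ by $C\sum_r(r/R)a_I\bar a\lesssim a_I\bar a/R$. All three bounds agree with \eqref{goal}.

\emph{Step 5: pairs with $|x_P-x_Q|>100$.} Now $r=1$ and $\mu_1=1/U$. If $x_P\in I$ and $x_Q\in I'$, then \eqref{max2} and subharmonicity give $k_{PQ}\lesssim\kappa(I,I')h_1(P)h_1(Q)$ whenever $\mathcal K_{PQ}\neq0$. Then \eqref{l2} gives the bound required in \eqref{ga}. By \eqref{key} and \eqref{l2}, the contribution of $(I,I')$ to \eqref{gb} is
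$$\lesssim\kappa(I,I')\sum_{x_P\in I}b_P\big(a_P+Uh_1(P)\big)\Big(a_{I'}+\frac{b_{I'}}U\Big)\lesssim\kappa(I,I')\,b_I\,(Ua_{I'}+b_{I'}).\qedhere$$
\end{proof}

\section{The local energy inequality}\label{s:loc}
\begin{theorem}\label{th:loc}
Let $\Om$ be smooth and bounded, and let $v$ be a smooth solution on $\overline\Om\times J$, $J=[t_1,t_2]$. Let $d>0$ and $U\geqslant3$ satisfy
$$\|v(t)\|_{B(y,d)}\leqslant U\quad\text{for all }y\in\R^2,\ t\in J,\qquad\text{and}\qquad|J|\,U^2\ln U\leqslant d^2 .$$
Then, for all $z$ and all $R\geqslant10^3d$, with an absolute constant $C$,
\begin{equation}\label{loc}
\int\phi_{z,R}|v(t_2)|^2+2\int_J\!\int\phi_{z,R}|\nabla v|^2\leqslant\int\phi_{z,R}|v(t_1)|^2+C\Big(\frac dR\Big)^{1/4}\mathcal E_{z,R}(J).
\end{equation}
\end{theorem}
\begin{proof}
The scaling $v\mapsto d\,v(dx,d^2t)$ preserves the equation and the energies, so we take $d=1$. Write $\mathcal E=\mathcal E_{z,R}(J)$, $\phi=\phi_{z,R}$ and $F=|\nabla v|+|v|^2$. Ladyzhenskaya's inequality on unit squares gives $\|F\|_S\lesssim U(\|\nabla v\|_{S^*}+\|v\|_{S^*})$. Since $|J|U^2\leqslant1$, it follows that
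\begin{equation}\label{F}
\int_J\|F\|_S\dd t\lesssim W_S\,\mathcal E^{1/2}.
\end{equation}

Take $\theta=\phi\wt\psi$ in \eqref{weak}. We have $\|D^2\theta-\phi D^2\psi\|_B\lesssim R^{-1}\mathcal E^{1/2}$, and $\int\phi\,v\otimes v:\nabla v=-\frac12\int|v|^2v\cdot\nabla\phi$. With $\mathcal L(f,f')=\int f\,\nabla\phi\cdot\nabla f'$, this gives
$$\Big|\frac12\frac{\rm d}{{\rm d}t}\int\phi|v|^2+\int\phi|\nabla v|^2+\mathcal L(\wt\psi,\partial_t\wt\psi)\Big|\lesssim R^{-1}\mathcal E^{1/2}\|F\|_B .$$
By \eqref{F}, the integral of the right side over $J$ is $\lesssim R^{-1}\mathcal E$.

It remains to treat $\mathcal L$. Write $\wt\psi=\beta+\iota$, with $\beta=\wt{\psi^b}$ and $\iota=\wt{\psi^i}$. By Green's formula,
$$\mathcal L(\beta,\partial_t\beta)-\mathcal L(\partial_t\beta,\beta)=\int\phi\,\zeta\,(\beta\,\partial_t\omega-\omega\,\partial_t\beta)=\mathcal K(\partial_t\omega,\omega).$$
(When $B$ is deep, all three expressions vanish.) Consequently
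$$\mathcal L(\wt\psi,\partial_t\wt\psi)=\Big(\mathcal L(\wt\psi,\partial_t\iota)-\mathcal L(\partial_t\iota,\beta)\Big)+\frac{\rm d}{{\rm d}t}\mathcal L\Big(\wt\psi-\frac\beta2,\beta\Big)+\frac12\mathcal K(\partial_t\omega,\omega).$$
We use \eqref{psib} and the identity $\mathcal L(f,f')=-\int f'\Div(f\nabla\phi)$. They show that
$$\big|\mathcal L(\wt\psi-\beta/2,\beta)\big|\lesssim R^{-1}\mathcal E^{1/2}\|\beta\|_B\lesssim R^{-1/4}\mathcal E,$$
and that the first bracket is $\lesssim R^{-1}\mathcal E^{1/2}\|\partial_t\iota\|_B$. By \eqref{weak}, estimate \eqref{psii} applies to $\partial_t\psi$. Together with \eqref{F}, it gives
$$\int_J\|\partial_t\iota\|_B\dd t\lesssim\sum_Sc_SW_S\,\mathcal E^{1/2}\lesssim R^{3/4}\mathcal E^{1/2}.$$
The last term is estimated in Proposition~\ref{p:K}.
\end{proof}

\section{The Navier--Stokes equations in $L^\infty$}\label{s:NS}
\subsection*{A priori estimates}
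In this subsection $\Om$ is smooth and bounded, $v_0\in\nabla^\perp\mathscr D(\Om)$ and $\|v_0\|_\infty\leqslant1$. The Leray solution is then global, smooth on $\overline\Om\times(0,\infty)$ and continuous on $\overline\Om\times[0,\infty)$; see \cite{So,Te}. By continuity, Theorem~\ref{th:loc} also holds with $t_1=0$. Put
$$E_R(t)=\sup_z\mathcal E_{z,R}([0,t]).$$
This is finite, continuous in $t$, and nondecreasing in $t$ and $R$. Below, $N\geqslant10^3$ is a sufficiently large absolute constant.

\begin{prop}\label{p:en}
$E_1(t)\leqslant\exp\exp(C+Ct)$ for all $t\geqslant0$.
\end{prop}
\begin{proof}
Let $\Lambda\geqslant9$ be an absolute constant, to be fixed below. For $k\geqslant0$ set
$$R_k=2^k,\qquad d_k=R_k/N,\qquad U_k^2=\Lambda R_k^2,\qquad T_0=0,\qquad T_{k+1}=T_k+\frac{d_k^2}{U_k^2\ln U_k}.$$
We prove by induction that $E_{R_k}(T_{k+1})\leqslant U_k^2$. Assume this for all $j<k$. Let $t\in[T_k,T_{k+1}]$ be such that $t=T_k$ or $E_{R_k}(t)\leqslant U_k^2$.

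For $s\leqslant t$, Theorem~\ref{th:loc} applies on each nontrivial interval $[T_j,T_{j+1}]\cap[0,s]$, with $d=d_j$, $U=U_j$ and the same radius $R=R_k$. We add these inequalities; the energies at the intermediate times cancel. Taking the supremum over $s$ and $z$, we get
$$E_{R_k}(t)\leqslant C_0R_k^2+C\sum_{j\leqslant k}\big(2^{j-k}/N\big)^{1/4}E_{R_k}(t),$$
where $C_0\geqslant3$ and $C$ do not depend on $\Lambda$ or $N$. For $N$ large this gives $E_{R_k}(t)\leqslant2C_0R_k^2$. With $\Lambda=4C_0$ this bound is $U_k^2/2$, and continuity in $t$ completes the induction step.

Finally, $T_{k+1}-T_k\gtrsim1/(k+1)$, so $T_k\gtrsim\ln(k+1)$. Hence $E_1(t)\leqslant\Lambda4^k$ for some $k\leqslant e^{Ct}$.
\end{proof}

\begin{prop}\label{p:sup}
$\|v(t)\|_\infty\leqslant\exp\exp\exp(C+Ct)$ for all $t\geqslant0$.
\end{prop}
\begin{proof}
Duhamel's formula and \eqref{sg} give, for $0<s\leqslant t$,
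\begin{equation}\label{duh}
\|v(t)\|_\infty\leqslant\frac{C_1}{\sqrt s}\sup_y\|v(t-s)\|_{B(y,\sqrt s)}+C_1\sqrt s\,\sup_{[t-s,t]}\|v\|_\infty^2 .
\end{equation}
Taking $s=t$ and arguing by continuity, we find an absolute $t_*>0$ such that $\|v\|_\infty\lesssim1$ on $[0,2t_*]$. Fix $T>2t_*$, and put $M=3+E_1(T)^{1/2}$ and $\varepsilon=(8C_1^2)^{-2}$.

We first show that the energy does not concentrate. Let $z\in\R^2$ and $t\in[t_*,T]$. Let $s\leqslant t_*$ be so small that $r=NM\sqrt{s\ln M}\leqslant1/2$. Theorem~\ref{th:loc} applies on subintervals of $[t-s,t]$, with $U=M$, $R=r$ and $d=r/N$. Write \eqref{loc} at every center $z'$, divide by $W_{z,r}(z')^2$, and use \eqref{center}. For $N$ large the last term is absorbed, and we get
$$\|v(t)\|^2_{B(z,r)}\leqslant\mathcal E_{z,r}([t-s,t])\lesssim\|v(t-s)\|^2_{z,r}.$$
In the last norm, the centers with $|y-z|>1/2$ contribute $\lesssim\sqrt rM^2$. By the inequalities of H\"older and Ladyzhenskaya, the other centers contribute $\lesssim rM(\|\nabla v(t-s)\|_{B(z,1)}+M)$. As $r\lesssim M^2\sqrt s$,
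$$\|v(t)\|^2_{B(z,r)}\lesssim M^3\Big(\sqrt s\,\|\nabla v(t-s)\|_{B(z,1)}+s^{1/4}\Big).$$
Let $s_1=cM^{-12}$ and $L=M^8/c$, where $c$ is a small absolute constant. Since $\int_0^t\|\nabla v\|^2_{B(z,1)}\leqslant M^2$, some $s\in[s_1e^{-L},s_1]$ satisfies $s\|\nabla v(t-s)\|^2_{B(z,1)}\leqslant M^2/L$. For $c$ small enough, and with $r_*^2=s_1e^{-L}$, we conclude that
$$\|v(t)\|^2_{B(z,r_*)}\leqslant\varepsilon\qquad\text{for all }z\in\R^2,\ t\in[t_*,T].$$

Let $m$ be the maximum of $\|v\|_\infty$ on $[0,T]$. We may assume that it is positive and attained at some $t\geqslant2t_*$. Put $\sqrt s=1/(2C_1m)$. If $\sqrt s\leqslant r_*$, then \eqref{duh} gives
$$m\leqslant(2C_1^2\sqrt\varepsilon+1/2)m=3m/4,$$
which is absurd. Hence $m\lesssim1/r_*\leqslant\exp(CM^8)$, and Proposition~\ref{p:en} concludes the proof.
\end{proof}

\subsection*{General domains and general data}
\begin{definition}
Let $v_0\in L^\infty_\sigma$. A \emph{global bounded mild solution} of \eqref{NS} is a field $v$, bounded on $\Om\times(0,T)$ for every $T$, such that
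\begin{equation}\label{mild}
v(t)=e^{-tA}v_0-\int_0^t\mathsf N(t-s)(v\otimes v)(s)\dd s\qquad\text{for all }t>0 .
\end{equation}
\end{definition}
By Theorem~\ref{th:res} and dominated convergence, such a field is continuous in space for $t>0$ and vanishes at every point of $\partial\Om$. As usual for non-decaying data, the integral formulation excludes flows driven by a pressure imposed at infinity.

\begin{theorem}\label{th:main}
Let $\Om\neq\R^2$ be any simply connected domain and let $v_0\in L^\infty_\sigma$. Then \eqref{NS}, with $\nu=1$, has exactly one global bounded mild solution. It satisfies
$$\|v(t)\|_\infty\leqslant\|v_0\|_\infty\exp\exp\exp\big(C+Ct\|v_0\|^2_\infty\big),$$
where $C$ is an absolute constant. It is a bounded pointwise limit of Leray solutions on $\Om$, and it solves \eqref{NS} in the sense of distributions.
\end{theorem}
\begin{proof}
The class of domains is invariant under dilations, so we may assume that $\|v_0\|_\infty\leqslant1$ and prove the bound of Proposition~\ref{p:sup}. Choose $v_{0,j}\in\nabla^\perp\mathscr D(\Om)$ with $\|v_{0,j}\|_\infty\leqslant1$ and $v_{0,j}\to v_0$ a.e.

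Fix $j$. By the energy inequality and local compactness, a subsequence of the Leray solutions on $\Om_n$ with datum $v_{0,j}$ converges to a Leray solution $v_j$ on $\Om$. This solution inherits the bound of Proposition~\ref{p:sup}. It satisfies \eqref{mild} with datum $v_{0,j}$, because $v_j\otimes v_j$ is square integrable on $\Om\times(0,T)$.

Fix $T$ and let $W=W_{0,\sqrt T}$. By \eqref{sg} and \eqref{center}, the functions $y_{ij}(t)=\|(v_i-v_j)(t)/W\|_\infty$ satisfy
$$y_{ij}(t)\leqslant\frac C{\sqrt t}\|v_{0,i}-v_{0,j}\|_{0,\sqrt T}+C_T\int_0^t\frac{y_{ij}(s)}{\sqrt{t-s}}\dd s\qquad\text{for }0<t\leqslant T.$$
They are uniformly bounded. So $y=\limsup_{i,j\to\infty}y_{ij}$ is bounded and, by Fatou's lemma, satisfies
$$y(t)\leqslant C_T\int_0^t(t-s)^{-1/2}y(s)\dd s.$$
This forces $y=0$. Hence $v_j(t)/W$ converges uniformly for each $t>0$. The limit $v$ of the $v_j$ satisfies \eqref{mild}, the equation in the sense of distributions, and the stated bound.

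Finally, let $v$ and $v'$ be two bounded mild solutions with the same datum. By \eqref{sg}, the function $\|v(t)-v'(t)\|_\infty$ satisfies an integral inequality of the same form as $y$. It therefore vanishes.
\end{proof}

\appendix
\section{List of the main function spaces and operators}
$$\begin{array}{|l|l|l|}
\hline
\text{Symbol}&\text{Meaning}&\text{Section}\\
\hline
H,\ V,\ L^\infty_\sigma&\text{solenoidal fields in }L^2,\ H^1_0,\ L^\infty&\ref{s:not}\\
\|\cdot\|_{z,R},\ W_{z,R},\ \phi_{z,R}&\text{uniformly local norm, its weight, cut-off}&\ref{s:not}\\
\mathscr W,\ \zeta&\text{Whitney squares and cut-off of the boundary layer}&\ref{s:not}\\
h_r,\ q_r=h_r/\delta&\text{harmonic measure of a circle, and its quotient by }\delta&\ref{s:not},\ \ref{s:tor}\\
\psi^b,\ \psi^i&\text{layer potential and interior potential}&\ref{s:pot}\\
A,\ \mathsf N(t)&\text{Stokes operator and }e^{-tA}\mathbb P\Div&\ref{s:not},\ \ref{s:stokes}\\
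\mathcal K,\ \mathcal E_{z,R}(J)&\text{exchange form and weighted local energy}&\ref{s:exch}\\
\hline
\end{array}$$

\begin{thebibliography}{99}
\bibitem{Ab1} K. Abe, The Navier--Stokes equations in a space of bounded functions, \emph{Comm. Math. Phys.} 338 (2015).
\bibitem{Ab2} K. Abe, Global well-posedness of the two-dimensional exterior Navier--Stokes equations for non-decaying data, \emph{Arch. Ration. Mech. Anal.} 227 (2018).
\bibitem{AG} K. Abe and Y. Giga, Analyticity of the Stokes semigroup in spaces of bounded functions, \emph{Acta Math.} 211 (2013).
\bibitem{AZ} P. Anthony and S. Zelik, Infinite-energy solutions for the Navier--Stokes equations in a strip revisited, \emph{Commun. Pure Appl. Anal.} 13 (2014).
\bibitem{Br} J. E. Brennan, The integrability of the derivative in conformal mapping, \emph{J. London Math. Soc.} 18 (1978).
\bibitem{GM} J. B. Garnett and D. E. Marshall, \emph{Harmonic Measure}, Cambridge University Press, 2005.
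\bibitem{GS} J. Geng and Z. Shen, Resolvent estimates in $L^\infty$ for the Stokes operator in nonsmooth domains, arXiv preprint, 2024.
\bibitem{GMS} Y. Giga, S. Matsui and O. Sawada, Global existence of two-dimensional Navier--Stokes flow with nondecaying initial velocity, \emph{J. Math. Fluid Mech.} 3 (2001).
\bibitem{LM} J. Lequeurre and A. Munnier, Vorticity and stream function formulations for the 2D Navier--Stokes equations in a bounded domain, \emph{J. Math. Fluid Mech.} 22 (2020).
\bibitem{MS1} P. Maremonti and S. Shimizu, Global existence of solutions to 2-D Navier--Stokes flow with non-decaying initial data in exterior domains, \emph{J. Math. Fluid Mech.} 20 (2018).
\bibitem{MS2} P. Maremonti and S. Shimizu, Global existence of solutions to 2-D Navier--Stokes flow with non-decaying initial data in half-plane, \emph{J. Differential Equations} 265 (2018).
\bibitem{Mu} A. Munnier, Square integrable surface potentials on non-smooth domains and application to the Laplace equation in $L^2$, arXiv:2212.08629.
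\bibitem{OA} OpenAI, preprint on Brennan's conjecture and inverse-square integral means, 2026. (Quoted from memory; no statement from it is assumed here.)
\bibitem{Sh1} Z. Shen, Bounds of Riesz transforms on $L^p$ spaces for second order elliptic operators, \emph{Ann. Inst. Fourier} 55 (2005).
\bibitem{Sh2} Z. Shen, Resolvent estimates for the Stokes operator in a three-dimensional Lipschitz domain, arXiv:2609.02552.
\bibitem{So} H. Sohr, \emph{The Navier--Stokes Equations. An Elementary Functional Analytic Approach}, Birkh\"auser, 2001.
\bibitem{Te} R. Temam, \emph{Navier--Stokes Equations. Theory and Numerical Analysis}, North-Holland, 1977.
\bibitem{Ze} S. Zelik, Infinite energy solutions for damped Navier--Stokes equations in $\R^2$, \emph{J. Math. Fluid Mech.} 15 (2013).
\end{thebibliography}

\end{document}
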